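# Weak limits of harmonic maps need not be harmonic, and the full two-sublattice Landau–Lifshitz–Gilbert system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct weakly harmonic maps from a three-dimensional domain into a smooth closed surface whose weak $H^1$ limit is not weakly harmonic. This answers the weak compactness question for harmonic maps in the negative, in the smallest possible dimensions. The same failure occurs in the two-sublattice model of antiferromagnets, where it is caused by the exchange term that Normington and Ruggeri had to omit from their convergence theory. Nevertheless, we prove that the full model has global weak solutions, and we obtain them as limits of a linear, decoupled finite element scheme.

## 1. Introduction

### The problem and previous results

A two-sublattice magnet is described by a map $u=(m_1,m_2):\Omega\to\mathbb S^2\times\mathbb S^2$, $\Omega\subset\mathbb R^3$, with energy
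$$\mathcal E(u)=\int_\Omega \tfrac{a_{11}}2|\nabla m_1|^2+\tfrac{a_{22}}2|\nabla m_2|^2+a_{12}\nabla m_1:\nabla m_2-a_0\,m_1\cdot m_2 .$$
Here the symmetric matrix $A=(a_{k\ell})$ is positive definite and $a_0\in\mathbb R$. The dynamics is the Landau–Lifshitz–Gilbert system
$$\partial_tm_\ell=\eta_\ell\, m_\ell\times\frac{\delta\mathcal E}{\delta m_\ell}+\alpha_\ell\, m_\ell\times\partial_tm_\ell,\qquad \ell=1,2,\tag{1}$$
with $\alpha_\ell,\eta_\ell>0$ and natural boundary conditions.

Normington and Ruggeri [NR, Theorems 4.8 and 5.4] prove that finite element approximations converge to critical points of $\mathcal E$ and to weak solutions of (1), provided that $a_{12}=0$. For $a_{12}\ne0$ the equations contain the product $\sum_i\partial_im_1\times\partial_im_2$, which they cannot pass to a weak limit [NR, Remark 4.9]. Even the existence of weak solutions is left open in that case.

This is an instance of a classical problem. Critical points of $\mathcal E$ with $a_0=0$ are weakly harmonic maps for a Riemannian metric on $\mathbb S^2\times\mathbb S^2$.

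> **Weak compactness problem** (see [W1, Question A], with $p=2$). Is every weak $H^1$ limit of weakly harmonic maps into a closed Riemannian manifold weakly harmonic?

The answer is known to be yes in the following cases:

- the target is a round sphere [Ch, Sh] or a homogeneous space [He, TW];
- the domain is two-dimensional [He, Be, FMS, Ri];
- the maps are minimizing [SU] or, more generally, stationary under domain variations [Li].

The analogue for $n$-harmonic maps in dimension $n$ is also true [W1]. To my knowledge the general problem has remained open in every dimension $n\ge3$.

### New results

Let $\Omega_L=(0,L)^2\times(-L,L)$.

**Theorem A.** There are a smooth surface of revolution $N\subset\mathbb R^3$, diffeomorphic to $\mathbb S^2$, a nonconstant geodesic $\gamma:[0,1]\to N$, and weakly harmonic maps $u_k:\Omega_1\to N$ such that
$$u_k\rightharpoonup\gamma(|x_3|)\quad\text{in }H^1(\Omega_1).$$
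The limit is not weakly harmonic: its tension field is $2\gamma'(0)$ times the area measure on $\{x_3=0\}$.

Adding dummy variables gives counterexamples in all higher dimensions. By the results above, neither the domain dimension nor the target dimension can be lowered.

**Theorem B.** Let $0<|a_{12}|<\min(a_{11},a_{22})$.

1. If $a_0=0$, the conclusion of Theorem A holds for $\mathbb S^2\times\mathbb S^2$ with the metric defined by $\mathcal E$.
2. If $a_0a_{12}>0$ and $L$ is large, there is a sequence of critical points of $\mathcal E$ on $\Omega_L$, with natural boundary conditions, whose weak $H^1$ limit is not a critical point.

When $a_{11}=a_{22}$, the hypothesis on $a_{12}$ covers every admissible nonzero value. So the obstacle met in [NR] cannot be removed using only the equation and the energy bound. It can be overcome by a suitable approximation.

**Theorem C.** Let $\Omega$ be a bounded Lipschitz polyhedron, $A$ any positive definite matrix, and $a_0\in\mathbb R$. For every $u^0\in H^1(\Omega;\mathbb S^2\times\mathbb S^2)$, system (1) has a global weak solution. The linear, decoupled finite element scheme (12) converges along a subsequence to such a solution, with no condition linking the mesh size to the time step.

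Section 7 gives the precise statement. The scheme contains a penalty term. I do not decide whether the unpenalized schemes of [NR] converge when $a_{12}\neq0$.

### Method and credit

We build a harmonic "defect" on $\mathbb R^3$ whose energy depends on its value at infinity. A layer of small defects then exerts a force that survives in the weak limit, like the "strange term" of Cioranescu and Murat [CM].

The defect minimizes a relaxed energy in the spirit of [BCL, BBC]. The idea of using a half-turn symmetry to prevent collapse to a constant, together with variations by local rotations, comes from Ziener's recent construction of nonconstant harmonic maps into the round sphere with constant trace [Zi]. His symmetry acts on the target by a rotation with isolated fixed points, so the value at infinity cannot vary. We need a reflection instead. This requires a different topological obstruction (Section 4) and a different competitor (Section 3).

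Theorem C uses penalization and monotonicity as in [CS], applied on time slices as in [Me, W2].

## 2. Preliminaries

Let $N=(\mathbb S^2)^n$ with $n\in\{1,2\}$. Put
$$g(x)=(-x_1,-x_2,x_3),\qquad \sigma(y)=(y_1,y_2,-y_3),$$
and let $\sigma$ act on each factor of $N$. Its fixed set is $N^\sigma=(\mathbb S^1)^n$, where $\mathbb S^1$ is the equator. A map $u$ is *equivariant* if $u\circ g=\sigma u$.

Let $G$ be a smooth $\sigma$-invariant metric on $N$, and let $V\ge0$ be a smooth $\sigma$-invariant function. Set
$$E(u;\Omega)=\int_\Omega|\nabla u|_G^2+V(u).$$

**Variations.** For $\varphi=(\varphi_\ell):\Omega\to(\mathbb R^3)^n$ write $\varphi\times u=(\varphi_\ell\times u_\ell)$. Let $e^\varphi u$ be obtained by applying the rotation $\exp(\varphi_\ell\times\cdot)$ to each $u_\ell$. The first variation has the form
$$\Lambda_u(\varphi):=\frac d{ds}\Big|_{s=0}E(e^{s\varphi}u;\Omega)=\int_\Omega a:\nabla\varphi+b\cdot\varphi,\qquad a\in L^2,\ b\in L^1.\tag{2}$$
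If such a functional vanishes on smooth test functions, it vanishes on bounded $H^1$ test functions by approximation. Every bounded $H^1$ tangent field $\psi$ along $u$ equals $(u\times\psi)\times u$. Hence $u$ solves the Euler–Lagrange equation exactly when $\Lambda_u=0$ on $C_c^\infty(\Omega)$. For $V=0$ this means that $u$ is weakly harmonic. Natural boundary conditions correspond to testing with all of $C^\infty(\overline\Omega)$.

**Symmetric criticality.** Put $\varphi^*=-\sigma\varphi\circ g$, and call $\varphi$ *symmetric* if $\varphi^*=\varphi$. If $g\Omega=\Omega$ and $u$ is equivariant, then $e^{\varphi^*}u=\sigma(e^\varphi u)\circ g$. So symmetric variations preserve equivariance, and
$$\Lambda_u(\varphi)=\Lambda_u\big(\tfrac12(\varphi+\varphi^*)\big).\tag{3}$$
It therefore suffices to test with symmetric $\varphi$.

We also use two standard facts.

**(L)** Let $Q(x,y)$ be a bounded family of nonnegative quadratic forms, measurable in $x$ and continuous in $y$. Then $\int Q(x,u)[\nabla u]$ is weakly sequentially lower semicontinuous on $H^1$. This follows from $Q[\nabla u_k]\ge2Q[\nabla u_k,\nabla u]-Q[\nabla u]$ with $Q=Q(x,u_k)$.

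**(Cap)** A compact set $S\subset\mathbb R^3$ with $\mathcal H^1(S)<\infty$ has zero capacity [EG, §4.7]. That is, there are smooth functions $0\le\omega_j\le1$, equal to $1$ near $S$, with $\omega_j\to0$ in $H^1$. Consequently, if a functional of the form (2) vanishes on test functions supported away from $S$, it vanishes identically.

## 3. Almost calibrated maps with given boundary values

For $v\in H^1(\Omega;\mathbb S^2)$ let
$$J(v)=\big(v\cdot\partial_2v\times\partial_3v,\ v\cdot\partial_3v\times\partial_1v,\ v\cdot\partial_1v\times\partial_2v\big).$$
Then $2|J(v)|\le|\nabla v|^2$. So for a 1-Lipschitz function $\xi$ the *excess*
$$\operatorname{Ex}(v,\xi)=|\nabla v|^2-2J(v)\cdot\nabla\xi$$
is nonnegative. The next lemma says that inserting many dipoles makes it arbitrarily small.

**Lemma 1.** Let $K$ be a closed cube, let $v:K\to\mathbb S^2$ be Lipschitz and not surjective, and let $\kappa>0$. There are $\tilde v\in H^1(K;\mathbb S^2)$, equal to $v$ near $\partial K$, and a 1-Lipschitz function $\xi$ vanishing on $\partial K$, such that
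$$\int_K\operatorname{Ex}(\tilde v,\xi)<\kappa.$$

*Proof.* We may take $K=[0,1]^3$. Let
$$\Pi(w)=\frac{(2\operatorname{Re}w,\,2\operatorname{Im}w,\,1-|w|^2)}{1+|w|^2}.$$
Then
$$\operatorname{Ex}(\Pi(w),\xi)=\frac{4\,Q_{\nabla\xi}(\nabla w)}{(1+|w|^2)^2},\qquad Q_e(a+ib)=|a|^2+|b|^2-2e\cdot(a\times b).$$
For $|e|\le1$, the form $Q_e$ is Hermitian on $\mathbb C^3$ and $0\le Q_e(Z)\le2|Z|^2$. If $(a,b,e)$ is a positive orthonormal frame, then $Q_e(a+ib)=0$. In that case, adding a complex multiple of $a+ib$ to $Z$ does not change $Q_e(Z)$.

**Step 1: a complex cutoff function.** We construct $\xi$ and $\Phi:K\to\mathbb C\cup\{\infty\}$, with $\Pi(\Phi)\in H^1$ and $\Phi=0$ near $\partial K$, such that
$$\int_K\operatorname{Ex}(\Pi(\Phi),\xi)+\int_K|\Phi-1|\quad\text{is arbitrarily small.}\tag{4}$$

For a large integer $M$ put
$$d_i=\operatorname{dist}(x_i,M^{-1}\mathbb Z),\qquad\xi=\min_i d_i,\qquad K'=\big[\tfrac1{2M},1-\tfrac1{2M}\big]^3 .$$
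On a face of $K'$ normal to $e_3$, the function $d_3$ takes its maximal value. Remove from this face its edges and the points where $d_1=d_2$ or $d_1d_2=0$. Do the same on the other faces. The removed set $S$ is a finite union of segments, and $\partial K'\setminus S$ consists of finitely many open polygons $P$. In a three-dimensional neighbourhood of each $P$, the gradient $\nabla\xi$ is a constant unit vector $e_P$ tangent to $P$.

By (Cap), choose a smooth $0\le\psi\le1$ that vanishes near $S$, with $\|1-\psi\|_{H^1(K)}$ small. For each $P$, let $s$ be the signed distance to its plane, positive towards $K'$. Let $t$ be a linear function with $\nabla t=e_P\times\nabla s$, and put $\zeta=s+it$. Then $Q_{e_P}(\nabla\zeta)=0$.

Choose relatively open sets $P'\Subset P$ containing $P\cap\operatorname{supp}\psi$. For small $\rho$, the prisms $P'\times\{|s|<\rho\}$ have disjoint closures in the interior of $K$. Moreover, in each prism $\nabla\xi=e_P$, the cube $K'$ is given by $s\ge0$, and $\psi$ vanishes near the lateral boundary.

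Fix $\omega\in C_c^\infty(-\rho,\rho)$ equal to $1$ near $0$. For $\delta>0$ define $\chi=\mathbf 1_{K'}$ outside the prisms, and inside them
$$\chi=\frac{\omega(s)}{1+e^{-\zeta/\delta}}+(1-\omega(s))\mathbf 1_{\{s>0\}} .$$
Set $\Phi=\psi^2\chi$. This function vanishes near $\partial K$. It is smooth away from finitely many segments, along which $\chi$ has simple poles.

We check that $\Pi(\Phi)\in H^1$. First,
$$\frac{|\chi\nabla(\psi^2)|^2}{(1+|\Phi|^2)^2}=\frac{4|\nabla\psi|^2|\chi|\,|\Phi|}{(1+|\Phi|^2)^2}\le 2|\nabla\psi|^2|\chi|,\tag{5}$$
and $\chi\in L^1$. Next, let $\varrho$ be the distance to a line of poles, and let $c$ be the value of $\psi^2$ at the nearest point of that line. Near the line, $\psi^2\le2c+C\varrho^2$, and $\varrho+\psi^2$ is comparable to $\varrho+c$. So for fixed $\delta$,
$$\frac{\psi^4|\nabla\chi|^2}{(1+|\Phi|^2)^2}\le\frac{C\psi^4}{(\varrho+\psi^2)^4}\le\frac{Cc^2}{(\varrho+c)^4}+C .$$
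The integral over a disc normal to the line is bounded uniformly in $c$. Thus the bounded map $\Pi(\Phi)$ has square integrable gradient off the segments. By (Cap) it belongs to $H^1$.

Now let $\delta\to0$ with all other choices fixed. The function $(1+e^{-\zeta})^{-1}-\mathbf 1_{\{s>0\}}$ is periodic in $t$ and integrable over a period strip. Hence $\chi\to\mathbf 1_{K'}$ in $L^1$. In each prism, $\nabla\chi$ is a complex multiple of $\nabla\zeta$, plus a term containing $\omega'$ that tends to zero uniformly. The multiple of $\nabla\zeta$ does not contribute to $Q_{e_P}$. Therefore (5) gives, with an absolute constant $C$,
$$\limsup_{\delta\to0}\int_K\operatorname{Ex}(\Pi(\Phi),\xi)\le C\int_K|\nabla\psi|^2 .$$
Also $\Phi\to\psi^2\mathbf 1_{K'}$ in $L^1$. Choosing first $M$, then $\psi$, then $\delta$ proves (4).

**Step 2: the boundary values.** Rotations of the target preserve $J$, so we may assume $v=\Pi(w_0)$ with $w_0$ bounded and Lipschitz. Put
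$$w=w_0+\frac{\Phi}{1-\Phi},\qquad\tilde v=\Pi(w).$$
The map $(a,z)\mapsto a+z/(1-z)$ is smooth from $\mathbb C\times\widehat{\mathbb C}$ to the Riemann sphere $\widehat{\mathbb C}$. Hence $\tilde v\in H^1$, and $\tilde v=v$ near $\partial K$.

On $\{\Phi=1\}$ we have $\nabla\tilde v=0$ almost everywhere. Elsewhere $\nabla w=\nabla w_0+(1-\Phi)^{-2}\nabla\Phi$, and
$$|1-\Phi|^2(1+|w|^2)=|1-\Phi|^2+|w_0(1-\Phi)+\Phi|^2\ge c\,(1+|\Phi|^2).$$
Thus, with $C$ depending only on $w_0$,
$$\operatorname{Ex}(\tilde v,\xi)\le C\operatorname{Ex}(\Pi(\Phi),\xi)+C(1+|w|^2)^{-2}.$$
As the quantity in (4) tends to zero, $|w|\to\infty$ in measure. So the integral of the right side tends to zero. ∎

## 4. The defect functional

Let $B=B_3(0)\subset\mathbb R^3$.

**Proposition 2.** There are $\theta\in(0,1)$ and a functional $D$, defined on equivariant maps in $H^1(B;\mathbb S^2)$ with values in $(-\infty,\infty]$, with the following properties.

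- **(a)** $\int_B|\nabla v|^2+D(v)$ is weakly sequentially lower semicontinuous, and $D(v)\ge-\theta\int_B|\nabla v|^2$.
- **(b)** $D(e^\varphi v)=D(v)$ for every symmetric $\varphi\in C^\infty(\overline B)$.
- **(c)** $D(q)\ge8\pi/5$ for every constant $q\in\mathbb S^1$.
- **(d)** There is an equivariant $v_*\in H^1_{\rm loc}(\mathbb R^3;\mathbb S^2)$, equal to $e_1$ outside $B$ and Lipschitz near the $x_3$-axis, with
$$\int_B|\nabla v_*|^2+D(v_*)<8\pi/5.$$

By (b), adding $D$ to an energy does not change its Euler–Lagrange equation. By (c) and (d), it prevents constants from being minimizers.

*Proof.* Use toroidal coordinates
$$x=\big((1+t\cos\vartheta)\cos\phi,\ (1+t\cos\vartheta)\sin\phi,\ t\sin\vartheta\big),$$
where $t$ is the distance to the horizontal unit circle. The half-turn $g$ is $\phi\mapsto\phi+\pi$. Let $\Sigma_t$ be the coordinate tori and let $U=\{4/5<t<9/10\}$.

The map $v_0=(\cos\vartheta,\sin\vartheta,0)$ is equivariant on $\overline U$, and
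$$\int_U|\nabla v_0|^2=4\pi^2\log\frac98<\frac{\pi^2}2<\frac{8\pi}5.\tag{6}$$
Let $\mathcal C$ be the set of smooth equivariant maps $\overline U\to\mathbb S^2$ that are homotopic to $v_0$ through continuous equivariant maps. Define
$$\overline E(v)=\inf\Big\{\liminf_j\int_U|\nabla v_j|^2:\ v_j\in\mathcal C,\ v_j\to v\text{ in }L^2(U)\Big\}.$$
This functional is lower semicontinuous in $L^2$. It satisfies $\overline E(v)\ge\int_U|\nabla v|^2$, with equality for $v_0$.

**Step 1: a parity invariant.** Let $v:\Sigma_t\to\mathbb S^2$ be continuous and equivariant. Its restriction to a half torus $\{\phi_0\le\phi\le\phi_0+\pi\}$ has boundary loops $c$ and $\sigma c$. Extend $c$ to a map $f$ of a disc, and close the two ends with $f$ and $\sigma f$. This gives a map between two-spheres.

The two end discs have opposite orientations, and $\sigma$ reverses orientation. So changing $f$ changes the degree by the same integer at both ends. The parity of the degree is therefore independent of $f$. By homotopy extension, it is invariant under equivariant homotopies of $v$.

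For $v_0$, take $f$ to be a homeomorphism onto the upper hemisphere. The degree is then $\pm1$. Hence the degree is odd for every $v\in\mathcal C$, every $t$ and every $\phi_0$.

**Step 2: $\overline E(q)\ge8\pi/5$ for $q\in\mathbb S^1$.** Let $v_j\in\mathcal C$ tend to $q$ in $L^2(U)$. Pass to a subsequence that realizes the lower limit of the energies and converges in $L^2(\Sigma_t)$ for almost every $t$. Since $U$ has thickness $1/10$, by Fatou's lemma it suffices to show for these $t$ that
$$\liminf_j\int_{\Sigma_t}|\nabla v_j|^2\ge16\pi.\tag{7}$$

Take a subsequence realizing this lower limit, which we may assume is finite. By Chebyshev's inequality there are meridians $\{\phi=\phi_j\}$ on which $v_j-q$ is bounded in $H^1$ and tends to zero in $L^2$. On these meridians it tends to zero uniformly.

So the corresponding loops lie in $\sigma$-invariant caps shrinking to $q$. Choose the fillings in Step 1 inside these caps. A map of odd degree is surjective. Hence the image of the half torus covers the complement of the cap, which has area $4\pi-o(1)$. By the area formula, the energy on the half torus is at least $8\pi-o(1)$. The other half has the same energy, and (7) follows.

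**Step 3: the competitor.** Write $x'=(x_1,x_2)$. Let $0\le\omega\le1$ be a smooth radial cutoff, equal to $1$ on $B_2$ and supported in $B$. Put
$$Y=\omega\cdot\big(|x'|-1,\ x_3,\ (\tfrac45-t)_+\,x_2\big)+(1-\omega)e_1 .$$
This field is Lipschitz and equivariant. It vanishes only at $\pm e_1$, and both zeros are nondegenerate. So $Y/|Y|$ is an $H^1_{\rm loc}$ extension of $v_0$, which we again call $v_0$. It equals $e_1$ outside $B$ and is locally Lipschitz away from $\pm e_1$.

Choose finitely many small disjoint closed cubes in $(B\setminus\overline U)\cap\{x_2>0\}$. We require that $v_0$ is not surjective on any of them, and that they contain all but an arbitrarily small part of the energy of $v_0$ in this region. Apply Lemma 1 in each cube, and call the resulting maps $v_*$ and $\xi$.

On the images of these cubes under $g$, define $v_*\circ g=\sigma v_*$ and $\xi\circ g=-\xi$. This preserves the excess, because $g$ preserves orientation and $\sigma$ reverses it. Everywhere else put $v_*=v_0$ and $\xi=0$.

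Then $\xi$ is 1-Lipschitz with compact support in $B\setminus\overline U$, and $\int_{B\setminus U}\operatorname{Ex}(v_*,\xi)$ is as small as we wish. By (6) we can arrange that
$$\int_B|\nabla v_*|^2-2\theta\int_BJ(v_*)\cdot\nabla\xi<\frac{8\pi}5$$
for $\theta=1$. It then also holds for some $\theta<1$. Fix this $\theta$ and this $\xi$, and define
$$D(v)=\Big(\overline E(v)-\int_U|\nabla v|^2\Big)-2\theta\int_BJ(v)\cdot\nabla\xi .$$

Properties (c) and (d) are now proved. The lower bound in (a) follows from $2|J(v)|\le|\nabla v|^2$. Lower semicontinuity follows from that of $\overline E$ and from (L) on $B\setminus U$.

**Step 4: invariance.** For symmetric $\varphi$, the map $v\mapsto e^\varphi v$ is a bijection of $\mathcal C$. The difference $|\nabla(e^\varphi v)|^2-|\nabla v|^2$ is affine in $\nabla v$, so its integral is weakly continuous. Therefore the first term of $D$ is invariant.

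For the second term, put $v^s=e^{s\varphi}v$ and differentiate $J(v^s)$, as in [Zi]. The terms without derivatives of $\varphi$ cancel by rotation invariance. What remains is
$$\partial_sJ(v^s)=\sum_{a=1}^3\nabla\varphi_a\times\nabla v^s_a=-\operatorname{curl}\sum_{a=1}^3v^s_a\nabla\varphi_a .$$
This is the curl of an $H^1$ field, so its integral against $\nabla\xi$ vanishes. ∎

## 5. A layer of defects

Return to the setting of Section 2. Let $G_0$ be the round metric, and fix constants $b_\ell>0$ with $G\ge\bigoplus_\ell b_\ell G_0$. Put
$$\mathcal D(u)=\sum_\ell b_\ell D(u_\ell|_B).$$
On any domain containing $B$, the functional $\int|\nabla u|_G^2+\mathcal D(u)$ is weakly lower semicontinuous, by (a) and by (L) applied to $G-\bigoplus b_\ell G_0$. It is bounded below by $(1-\theta)\int|\nabla u|_G^2$.

For $q\in N^\sigma$ define the *defect energy*
$$W(q)=\min\Big\{\int_{\mathbb R^3}|\nabla w|_G^2+\mathcal D(w):\ w:\mathbb R^3\to N\text{ equivariant},\ \nabla w\in L^2,\ w-q\in L^6\Big\}.$$
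Rotating $v_*$ about $e_3$ in each factor of the target shows that $W$ is finite. The Sobolev inequality $\|w-q\|_{L^6}\le C\|\nabla w\|_{L^2}$ and the direct method show that the minimum is attained and that $W$ is lower semicontinuous.

**Proposition 3.** Let $L,\lambda>0$. Let $\Gamma$ be either $H^1((0,L);N^\sigma)$ (the *free case*) or its subset defined by $\gamma(L)=p$, for a given $p\in N^\sigma$. Put
$$I(\gamma)=\lambda W(\gamma(0))+\int_0^L|\gamma'|_G^2+V(\gamma).$$
There are a minimizer $\gamma$ of $I$ in $\Gamma$ and weak solutions $u_k$ of the Euler–Lagrange equation of $E$ on $\Omega_L$ such that
$$u_k\rightharpoonup\gamma(|x_3|)\quad\text{in }H^1(\Omega_L).$$
In the free case, the $u_k$ satisfy natural boundary conditions on all of $\partial\Omega_L$.

*Proof.* **Construction.** For large $k$ put
$$d=L/k,\qquad r=\lambda d^2,\qquad R=\frac d{2r}\to\infty,\qquad C_k=(-d/2,d/2)^2\times(0,L).$$
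For a map $u$ on the column $C_k$, let $\hat u(y)=u(ry+\frac d2e_3)$. The bottom cube $C_k\cap\{x_3<d\}$ corresponds to $y\in(-R,R)^3$. Since $r/d^2=\lambda$, the quantity $d^{-2}\int|\nabla u|_G^2$ over any region equals $\lambda\int|\nabla\hat u|_G^2$ over the corresponding region.

Minimize
$$I_k(u)=d^{-2}E(u;C_k)+\lambda\mathcal D(\hat u)$$
among equivariant maps. Except in the free case, impose $u=p$ on the top face. The functional is lower semicontinuous and satisfies
$$I_k(u)\ge(1-\theta)\,d^{-2}E(u;C_k),\tag{8}$$
so a minimizer $u_k$ exists. By (b) and (3), $\Lambda_{u_k}(\varphi)=0$ for all $\varphi\in C^\infty(\overline{C_k})$ that vanish near the top face. In the free case this holds for all $\varphi\in C^\infty(\overline{C_k})$.

Translate the column to $(0,d)^2\times(0,L)$. Extend $u_k$ to $\Omega_L$ by even reflections in the lateral faces and in $\{x_3=0\}$. The extension is in $H^1$. Its first variation is the sum of those of the $2k^2$ columns, so it solves the stated problem.

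**Upper bound.** We show that for every $\tilde\gamma\in\Gamma$,
$$\limsup_k I_k(u_k)\le I(\tilde\gamma).\tag{9}$$
Let $q=\tilde\gamma(0)$, let $w$ attain $W(q)$, and put $Q_R=(-R,R)^2$. By Hölder's inequality,
$$\int_{Q_R\times(R/2,R)}|\nabla w|^2+R^{-2}|w-q|^2\to0 .$$
So there is a height $s\in(R/2,R)$ at which the slice $f=w(\cdot,s)$ satisfies
$$\kappa_R:=R\int_{Q_R}|\nabla f|^2+R^{-2}|f-q|^2\to0 .$$
Let $\bar f$ be the mean of $f$. For $0\le t\le1$ define
$$\tilde w(y',s+Rt)=\frac1{|Q_R|}\int_{Q_R}f\big((1-t)y'+tz\big)\,dz+t(q-\bar f).$$
This map is equivariant. It equals $f$ at $t=0$ and $q$ at $t=1$.

To estimate its gradient, apply Jensen's inequality and change variables, in $y'$ if $t\le1/2$ and in $z$ otherwise. This gives
$$\int|\nabla\tilde w|^2\le CR\int_{Q_R}|\nabla f|^2+CR\,|q-\bar f|^2\le C\kappa_R.$$
The first term of $\tilde w$ is the mean of $f$ over a subsquare of $Q_R$. So the two-dimensional Poincaré inequality gives $\operatorname{dist}(\tilde w,N)^2\le C\kappa_R/R$. We may therefore normalize each component of $\tilde w$, and the energy remains $O(\kappa_R)$.

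Now build a competitor on the column. Use $w$ for $y_3<s$, then the normalized $\tilde w$, then the constant $q$ up to $x_3=2d$. On $2d<x_3<L$, use $\tilde\gamma$ reparametrized affinely. The potential contributes $O(d)$ to $I_k$ below height $2d$. The value of $I_k$ on this competitor tends to $I(\tilde\gamma)$, which proves (9).

**Compactness.** By (8) and (9), $u_k$ is bounded in $H^1(\Omega_L)$. Let $\gamma_k(x_3)$ be its mean over a cross-section of the column. The curves $\gamma_k$ are bounded in $H^1(0,L)$, so a subsequence converges uniformly to some $\gamma$. Poincaré's inequality gives
$$\|u_k-\gamma_k(|x_3|)\|_{L^2(\Omega_L)}\le Cd.$$
Thus $u_k\rightharpoonup\gamma(|x_3|)$, and $\gamma$ takes values in $N$. Equivariance gives $\sigma\gamma_k=\gamma_k$. Hence $\gamma\in\Gamma$.

**Lower bound.** The maps $\hat u_k$ have bounded Dirichlet energy on $(-R,R)^3$. Their means there are $c_k=d^{-1}\int_0^d\gamma_k$, which tend to $\gamma(0)$. The scale-invariant Sobolev–Poincaré inequality bounds $\hat u_k-c_k$ in $L^6((-R,R)^3)$. So a subsequence converges weakly in $H^1_{\rm loc}(\mathbb R^3)$ to a map $w$ that is admissible for $W(\gamma(0))$.

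Fix $\rho>3$ and $\delta>0$. For large $k$ the regions $\{|y|<\rho\}$ and $\{x_3>\delta\}$ are disjoint. Lower semicontinuity on each gives
$$\liminf_kI_k(u_k)\ge\lambda\Big(\int_{B_\rho}|\nabla w|_G^2+\mathcal D(w)\Big)+\int_\delta^L|\gamma'|_G^2+V(\gamma).$$
Letting $\rho\to\infty$ and $\delta\to0$ yields $\liminf I_k(u_k)\ge I(\gamma)$. By (9), $\gamma$ minimizes $I$. ∎

The curve $\gamma$ minimizes the integral in $I$ among curves with the same endpoints. It is therefore smooth on $[0,L]$, and $|\gamma'|_G^2-V(\gamma)$ is constant. If $\gamma'(0)\ne0$, the tension field of $\gamma(|x_3|)$ has the singular part $2\gamma'(0)\,\mathcal H^2|_{\{x_3=0\}}$. In that case the limit does not solve the Euler–Lagrange equation.

**Corollary 4.** If $W$ is not constant, the conclusion of Theorem A holds for $(N,G)$.

*Proof.* Let $\operatorname{dist}$ be the intrinsic distance on the connected manifold $N^\sigma$. There are $p,q\in N^\sigma$ with
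$$W(q)+\operatorname{dist}(p,q)^2<W(p).$$
Otherwise $|W(p)-W(q)|\le\operatorname{dist}(p,q)^2$ for all $p,q$, and $W$ would be constant.

Apply Proposition 3 with this $p$, with $V=0$, and with $L=\lambda=1$. The constant curve $p$ does not minimize $I$. So $\gamma$ is a nonconstant geodesic of $N^\sigma$. It is also a geodesic of $N$, since the fixed set of an isometry is totally geodesic. ∎

## 6. Proofs of Theorems A and B

### Proof of Theorem A

Points have zero capacity in two dimensions. So there are smooth functions $f_j$ on $\mathbb S^2$, depending only on the distance to $-e_1$, such that

- $f_j=j$ near $-e_1$;
- $f_j$ is supported within distance $1/j$ of $-e_1$;
- $\int_{\mathbb S^2}|\nabla f_j|^2\to0$.

Take $n=1$, $b_1=1$ and $G_j=G_0+df_j\otimes df_j$, with defect energy $W_j$. If $\vartheta$ is the distance to $-e_1$, then $G_j$ is the metric of the surface of revolution with profile $(\sin\vartheta,z(\vartheta))$, where $z'=(\sin^2\vartheta+f_j'^2)^{1/2}$. This surface is smooth, since it is round near both poles. By Corollary 4, it suffices to prove
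$$\limsup_jW_j(e_1)<\frac{8\pi}5\le\liminf_jW_j(-e_1).\tag{10}$$

*The right inequality.* Suppose $W_j(-e_1)$ is bounded along a subsequence, and let $w_j$ be the minimizers. Both $\nabla w_j$ and $\nabla(f_j\circ w_j)$ are bounded in $L^2$. Sobolev's inequality gives $\|f_j\circ w_j-j\|_{L^6}\le C$. So the set where $w_j\notin\operatorname{supp}f_j$ has measure at most $Cj^{-6}$. Hence $w_j\rightharpoonup-e_1$ in $H^1(B)$, and (a) and (c) give the claim.

*The left inequality.* We perturb $v_*$ and average over the perturbations. Let $\omega$ be a radial cutoff equal to $1$ on $B$ and supported in $B_4$. For $a\in\mathbb R^3$ with $|a|<\delta$ put
$$\varphi_a=\omega\cdot(0,\ a_1x_1+a_2x_2,\ a_3),\qquad v_a=e^{\varphi_a}v_* .$$
The fields $\varphi_a$ are symmetric. By (b) and (d), for small $\delta$,
$$\sup_{|a|<\delta}\Big(\int_{\mathbb R^3}|\nabla v_a|^2+D(v_a)\Big)<\frac{8\pi}5.\tag{11}$$

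For small $\delta$ and large $j$, we can have $v_a(x)\in\operatorname{supp}f_j$ only if $x\in B$ and $y=v_*(x)$ is close to $-e_1$. For such $y$, the map $(s_2,s_3)\mapsto e^{(0,s_2,s_3)}y$ is uniformly bi-Lipschitz on a fixed neighbourhood of $0$. Changing variables gives
$$\int_{|a|<\delta}|\nabla f_j|^2(v_a(x))\,da\le\frac C{|x'|}\int_{\mathbb S^2}|\nabla f_j|^2 .$$
Consequently
$$\int_{|a|<\delta}\int_{\mathbb R^3}|\nabla(f_j\circ v_a)|^2\,dx\,da\le C\int_B\frac{1+|\nabla v_*|^2}{|x'|}\,dx\ \int_{\mathbb S^2}|\nabla f_j|^2\longrightarrow0 .$$
The integral over $B$ is finite because $v_*$ is Lipschitz near the axis. So we can choose $a=a(j)$ with $\int|\nabla(f_j\circ v_a)|^2\to0$. Together with (11), this proves (10). ∎

### Proof of Theorem B

Replacing $m_2$ by $-m_2$ changes the signs of both $a_{12}$ and $a_0$. So we may assume $a_{12}=-\beta<0$. Put $b_\ell=a_{\ell\ell}-\beta>0$. The gradient part of $2\mathcal E$ then has density
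$$|\nabla u|_G^2=b_1|\nabla m_1|^2+b_2|\nabla m_2|^2+\beta|\nabla(m_1-m_2)|^2 .$$

Let $W_0$ be the defect energy of a single round sphere, with weight $1$. By (b), it does not depend on $q\in\mathbb S^1$. Its minimizers are weakly harmonic by (b) and (3). They are nonconstant by (c) and (d).

We claim that
$$W(q_1,q_2)\ge W_*:=(b_1+b_2)W_0,\quad\text{with equality exactly when }q_1=q_2 .$$
The inequality follows by dropping the $\beta$ term. If $q_1=q_2$, equality is attained by taking $m_1=m_2$ to be a minimizer for $W_0$.

Conversely, suppose equality holds and $c=q_1-q_2\ne0$. Let $(m_1,m_2)$ be a minimizer. Then $m_1-m_2\equiv c$, and $m_1$ is a minimizer for $W_0$. From $|m_1|=|m_1-c|=1$ we get $m_1\cdot c=|c|^2/2$. Taking the scalar product of $-\Delta m_1=|\nabla m_1|^2m_1$ with $c$ gives $|\nabla m_1|^2|c|^2=0$. Thus $m_1$ is constant, a contradiction.

So $W$ is not constant, and part 1 follows from Corollary 4.

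For part 2 we have $a_0<0$. Up to an additive constant, $2\mathcal E=E$ with $V=|a_0|\,|m_1+m_2|^2$. The nonnegative lower semicontinuous functions $V$ and $W-W_*$ have no common zero on $N^\sigma$. Hence
$$c_0:=\min_{N^\sigma}(V+W-W_*)>0 .$$

Apply the free case of Proposition 3 with $\lambda=L\ge1$. A curve that moves from a parallel pair to an antiparallel pair in unit time, and then stays there, shows that
$$I(\gamma)\le LW_*+C_0,$$
with $C_0$ independent of $L$.

Suppose $\gamma'(0)=0$. Then $V(\gamma)=V(\gamma(0))+|\gamma'|_G^2\ge V(\gamma(0))$ along the whole curve. Hence
$$I(\gamma)\ge L\,(W+V)(\gamma(0))\ge LW_*+Lc_0 .$$
This is impossible for $L>C_0/c_0$. So for such $L$ we have $\gamma'(0)\neq0$, and the limit $\gamma(|x_3|)$ is not a critical point. ∎

## 7. Existence and convergence for the full model

In this section $N=\mathbb S^2\times\mathbb S^2$, and $A$ acts on pairs $(m_1,m_2)$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $L^2$ product and norm in space.

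### Weak solutions and the scheme

A *global weak solution* of (1) is a map $u\in L^\infty(0,\infty;H^1(\Omega;N))$, with $\partial_tu\in L^2(\Omega\times(0,\infty))$ and $u(0)=u^0$, that satisfies two conditions for every $T>0$. First,
$$\int_0^T\Big(\sum_\ell\eta_\ell^{-1}\langle\alpha_\ell\partial_tm_\ell+m_\ell\times\partial_tm_\ell,\ \varphi_\ell\times m_\ell\rangle+\mathcal E'(u)[\varphi\times u]\Big)dt=0$$
for all $\varphi\in(H^1\cap L^\infty)(\Omega\times(0,T);\mathbb R^6)$. Second,
$$\mathcal E(u(T))+\sum_\ell\frac{\alpha_\ell}{\eta_\ell}\int_0^T\|\partial_tm_\ell\|^2dt\le\mathcal E(u^0).$$
By the triple product identities this is [NR, Definition 2.1]. The test functions are taken bounded so that the $a_{12}$ term is defined.

Fix a smooth radial function $F_0$ on $\mathbb R^3$ that equals $\frac12(|m|-1)^2$ for $|m|\ge\frac12$ and is positive for $|m|<\frac12$. Put
$$F(u)=F_0(m_1)+F_0(m_2),\qquad\mathcal E_\varepsilon(u)=\mathcal E(u)+\varepsilon^{-2}\int_\Omega F(u).$$
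Then
$$|F''|\le C,\qquad|F'|^2+\operatorname{dist}(\cdot,N)^2\le CF,\qquad F'(u)\cdot(\varphi\times u)=0 .$$
Moreover $F''\ge-2|F'|\,\mathrm{Id}$ wherever $|m_1|,|m_2|\ge\frac12$.

Let $\mathcal S_h$ be the space of continuous piecewise affine $\mathbb R^3$-valued functions on a shape-regular tetrahedral mesh of size $h$. Let $u_h^0$ be the Scott–Zhang interpolant [SZ] of $u^0$. Write $\bar m=m/\max(1,|m|)$. Given $u_h^i=(m^i_1,m^i_2)$, find $v_\ell^i\in\mathcal S_h$, for $\ell=1,2$, such that
$$\eta_\ell^{-1}\langle\alpha_\ell v^i_\ell+\bar m^i_\ell\times v^i_\ell,\phi\rangle+\tau a_{\ell\ell}\langle\nabla v^i_\ell,\nabla\phi\rangle=-\partial_{m_\ell}\mathcal E_\varepsilon(u_h^i)[\phi]\qquad\forall\phi\in\mathcal S_h.\tag{12}$$
Then set $u_h^{i+1}=u_h^i+\tau v^i$. Each step consists of two independent coercive linear systems.

**Theorem C (precise form).** Let $h,\tau,\varepsilon\to0$ with $(h+\tau)/\varepsilon^2\to0$. For example, take $\varepsilon=(h+\tau)^{1/3}$.

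1. A subsequence of the piecewise affine time interpolants converges weakly-$*$ in $L^\infty(0,\infty;H^1)$ to a global weak solution of (1).
2. If the iteration is stopped at indices $i$ with $\|v^i\|\to0$, then every weak $H^1$ limit point of $u_h^i$ is a critical point of $\mathcal E$. Such indices always exist.

### Compactness for the penalized equation

Put $\mathcal B(u,\varphi)=\int A\nabla u:\nabla(\varphi\times u)$.

**Lemma 5.** Let $O\subset\mathbb R^3$ be a ball, let $\varepsilon_k\to0$, and let $u_k\rightharpoonup u$ in $H^1(O;\mathbb R^6)$. Suppose that $\varepsilon_k^{-2}\int_OF(u_k)$ is bounded and that
$$-A\Delta u_k+\varepsilon_k^{-2}F'(u_k)=f_k\rightharpoonup f\quad\text{in }L^2(O).\tag{13}$$
Then $\mathcal B(u,\varphi)=\langle f,\varphi\times u\rangle$ for all $\varphi\in C_c^\infty(O)$.

*Proof.* The limit takes values in $N$, and each $u_k$ lies in $H^2_{\rm loc}$. Put
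$$e_k=\tfrac12A\nabla u_k:\nabla u_k+\varepsilon_k^{-2}F(u_k),\qquad\Theta_k(x,r)=\frac1r\int_{B_r(x)}e_k .$$

**Monotonicity.** The tensor $T_{ij}=e_k\delta_{ij}-A\partial_iu_k\cdot\partial_ju_k$ satisfies $\partial_iT_{ij}=f_k\cdot\partial_ju_k$. Also $\operatorname{tr}T\ge e_k$, and $T(\nu,\nu)\le e_k$ for unit vectors $\nu$. Integrating against the radial vector field on $B_r(x)$ gives
$$\partial_r\Theta_k\ge-r^{-1}\|f_k\|\,\|\nabla u_k\|_{L^2(B_r(x))}\ge-Cr^{-1/2}\Theta_k^{1/2}.$$
Hence $\Theta_k^{1/2}+Cr^{1/2}$ is nondecreasing in $r$.

**Small energy.** We claim that there is $\delta>0$ with the following property. If $B_{4s}(x_0)\Subset O$ and $\Theta_k(x_0,4s)+s\le\delta^2$ for large $k$, then $u_k$ is bounded in $H^2(B_{s/2}(x_0))$.

By monotonicity,
$$\Theta_k(x,r)\le C\delta^2\qquad\text{for }x\in B_s(x_0),\ 0<r\le s.\tag{14}$$
Let $\varepsilon_k\le s$ and $x\in B_s(x_0)$. By (13) and (14), the rescaled map $w(y)=u_k(x+\varepsilon_ky)$ satisfies
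$$\int_{B_1}|\nabla w|^2+F(w)+|\Delta w|^2\le C\delta^2 .$$
The interior $H^2$ estimate and the embedding $H^2\subset C^0$ bound its oscillation on $B_{1/2}$ by $C\delta$. So $\operatorname{dist}(u_k,N)\le C\delta\le\frac12$ on $B_s(x_0)$. By (13), on this ball,
$$\varepsilon_k^{-2}F''(u_k)\ge-C(|\Delta u_k|+|f_k|)\,\mathrm{Id}.$$

Let $\omega\in C_c^\infty(B_s(x_0))$ equal $1$ on $B_{s/2}(x_0)$, with $0\le\omega\le1$ and $|\nabla\omega|\le C/s$. Put $Z=\omega^2\nabla u_k$. Multiply (13) by $-\operatorname{div}(\omega^4\nabla u_k)$, integrate the potential term by parts, and use Young's inequality. This gives
$$\int\omega^4|\Delta u_k|^2\le C\int\omega^4|\nabla u_k|^4+C_s ,$$
where $C_s$ depends on $s$ but not on $k$. Since $\|\nabla Z\|^2=\|\operatorname{div}Z\|^2+\|\operatorname{curl}Z\|^2$, it follows that
$$\|\nabla Z\|^2\le C\int\omega^4|\nabla u_k|^4+C_s.\tag{15}$$

We bound the quartic term by Hedberg's argument [Hed]. Let $H=\mathcal M|\nabla Z|+\delta s^{-2}$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. For almost every $x\in B_s(x_0)$ and all $r\le s$, (14) gives
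$$|Z(x)|\le Cr\,\mathcal M|\nabla Z|(x)+\frac1{|B_r|}\int_{B_r(x)}|Z|\le CrH(x)+\frac{C\delta\,\omega(x)^2}r .$$
Where $\omega(x)>0$, choose $r=\omega(x)(\delta/H(x))^{1/2}\le s$. This yields $\omega^4|\nabla u_k|^4\le C\delta^2H^2$. By the maximal theorem,
$$\int\omega^4|\nabla u_k|^4\le C\delta^2\|\nabla Z\|^2+C_s .$$
For small $\delta$ the first term is absorbed in (15). This proves the claim.

**Passage to the limit.** Pass to a subsequence with $e_k\,dx\rightharpoonup\mu$ as measures. Let $\Sigma$ be the relatively closed set of points having no neighbourhood on which $u_k$ is bounded in $H^2$. By the claim, $\mu(\overline{B_{4s}(x)})\ge2\delta^2s$ whenever $x\in\Sigma$, $s\le\delta^2/2$ and $B_{4s}(x)\Subset O$. A Vitali covering shows that compact subsets of $\Sigma$ have finite $\mathcal H^1$ measure.

Off $\Sigma$, the convergence is locally uniform and strong in $H^1_{\rm loc}$. Testing (13) with $\varphi\times u_k$ removes the penalty term and gives the identity for $\varphi$ supported off $\Sigma$. By (Cap), it holds for all $\varphi$. ∎

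### Proof of Theorem C

**Step 1: stability.** Test (12) with $v^i_\ell$ and expand $\mathcal E_\varepsilon(u_h^i+\tau v^i)$ to second order. Since $A\le2\operatorname{diag}(a_{11},a_{22})$ and $|F''|\le C$, we obtain
$$\mathcal E_\varepsilon(u_h^{i+1})+\tau\sum_\ell\Big(\frac{\alpha_\ell}{\eta_\ell}-\frac{C\tau}{\varepsilon^2}\Big)\|v^i_\ell\|^2\le\mathcal E_\varepsilon(u_h^i).\tag{16}$$
We have $u^0_h\to u^0$ in $H^1$ and $\|u_h^0-u^0\|\le Ch$. Hence $\mathcal E_\varepsilon(u_h^0)\to\mathcal E(u^0)$. For small $\varepsilon$ we also have $|a_0m_1\cdot m_2|\le\frac12\varepsilon^{-2}F(u)+C$. Therefore
$$\sup_i\Big(\|u_h^i\|_{H^1}^2+\varepsilon^{-2}\int_\Omega F(u_h^i)\Big)+\tau\sum_{i\ge0}\|v^i\|^2\le C.\tag{17}$$

**Step 2: a single time step.** Put
$$f^i_\ell=a_0m^i_{3-\ell}-\eta_\ell^{-1}(\alpha_\ell v^i_\ell+\bar m^i_\ell\times v^i_\ell).$$
Consider any sequence of parameters and indices along which $\|v^i\|$ is bounded, $u_h^i\rightharpoonup u$ in $H^1$, and $f^i\rightharpoonup f$ in $L^2$. We claim that
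$$\mathcal B(u,\varphi)=\langle f,\varphi\times u\rangle\qquad\text{for all }\varphi\in C^\infty(\overline\Omega).\tag{18}$$

Define
$$\rho(\phi)=\langle A\nabla u_h^i,\nabla\phi\rangle+\langle\varepsilon^{-2}F'(u_h^i)-f^i,\phi\rangle,\qquad\rho_0(\phi)=-\tau\sum_\ell a_{\ell\ell}\langle\nabla v^i_\ell,\nabla\phi_\ell\rangle .$$
By (12), $\rho-\rho_0$ vanishes on $\mathcal S_h^2$. By (17), $\tau\|\nabla v^i\|\le C$ and $\|\varepsilon^{-2}F'(u_h^i)\|\le C/\varepsilon$. Subtracting the Scott–Zhang interpolant of $\phi$ and using $h\le\varepsilon$ gives
$$|(\rho-\rho_0)(\phi)|\le Ch^{j-1}\|\phi\|_{H^j(\Omega)},\qquad j=1,2 .$$
Also $|\rho_0(\phi)|\le C\|\phi\|_{H^1}$. If $\partial_\nu\phi=0$ on $\partial\Omega$, integration by parts gives $|\rho_0(\phi)|\le C\tau\|\phi\|_{H^2}$.

Let $O$ be either a ball in $\Omega$, or a ball centred on a face such that $O\cap\Omega$ is a half ball. In the second case extend all functions evenly to $O$. This amounts to testing on the half ball with $\phi$ plus its reflection, which has zero normal derivative. In both cases,
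$$-A\Delta u_h^i+\varepsilon^{-2}F'(u_h^i)=f^i+\rho\quad\text{in }O,$$
and for a fixed cutoff $\omega\in C_c^\infty(O)$,
$$\|\omega\rho\|_{H^{-1}(\mathbb R^3)}\le C,\qquad\|\omega\rho\|_{H^{-2}(\mathbb R^3)}\le C(h+\tau).$$

Let $z=A^{-1}(1-\Delta)^{-1}(\omega\rho)$ on $\mathbb R^3$. Then $z$ is bounded in $H^1$ and $\|z\|=o(\varepsilon^2)$. On a smaller concentric ball where $\omega=1$, the map $\tilde u=u_h^i-z$ solves
$$-A\Delta\tilde u+\varepsilon^{-2}F'(\tilde u)=f^i+Az+\varepsilon^{-2}\big(F'(\tilde u)-F'(u_h^i)\big).$$
The right side tends weakly to $f$ in $L^2$. Moreover $\tilde u\rightharpoonup u$ in $H^1$, and $F(\tilde u)\le CF(u_h^i)+C|z|^2$. So Lemma 5 applies. On boundary balls we use its conclusion with evenly extended test functions, which are Lipschitz.

A partition of unity now gives (18) for all $\varphi$ vanishing near the edges of $\Omega$. The edges are removable by (Cap), so (18) is proved.

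If $\|v^i\|\to0$, then $f_\ell=a_0m_{3-\ell}$, and (18) says that $u$ is a critical point. Such indices exist by (17). This proves part 2.

**Step 3: integration in time.** Index the parameters by $k$. Let $u_k$ be the piecewise affine time interpolant, and let $u_k^-,v_k,f_k$ be the piecewise constant ones. By (17) and the Arzelà–Ascoli theorem, along a subsequence and for every $T$:

- $u_k\to u$ in $C([0,T];L^2)$ and weakly-$*$ in $L^\infty(0,\infty;H^1)$;
- $u_k^-(t)\rightharpoonup u(t)$ in $H^1$ for every $t$;
- $v_k\rightharpoonup\partial_tu$ in $L^2(\Omega\times(0,\infty))$.

The limit takes values in $N$ and satisfies $u(0)=u^0$. Furthermore $f_k\rightharpoonup f$ in $L^2(\Omega\times(0,T))$, where
$$f_\ell=a_0m_{3-\ell}-\eta_\ell^{-1}(\alpha_\ell\partial_tm_\ell+m_\ell\times\partial_tm_\ell).$$

For a smooth space-time test function $\varphi$ put
$$X_k(t)=\mathcal B(u(t),\varphi(t))-\langle f_k(t),\varphi(t)\times u(t)\rangle .$$
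Then $|X_k(t)|\le C(1+\|v_k(t)\|)$. Fix $M\ge1$ and $t$. Every subsequence with $\|v_k(t)\|\le M$ has a further subsequence on which $f_k(t)$ converges weakly. Along it, $X_k(t)\to0$ by Step 2. So $X_k\mathbf 1_{\{\|v_k\|\le M\}}\to0$ pointwise and boundedly. On the other hand, (17) gives
$$\int_{(0,T)\cap\{\|v_k\|>M\}}|X_k|\,dt\le\frac CM .$$
Hence $\int_0^TX_k\,dt\to0$. This is the weak equation for smooth $\varphi$, and approximation extends it to bounded $H^1$ test functions.

Finally, sum (16) over $0\le i<\lceil T/\tau\rceil$ and drop the nonnegative penalty on the left. Weak lower semicontinuity gives the energy inequality for every $T$. ∎
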